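\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\YM}{\operatorname{YM}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\br}{\langle}
\newcommand{\kt}{\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Yang--Mills Connections and Instantons on Connected Sums and Surgeries of 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every principal bundle with compact connected structure group over a closed oriented 4-manifold carries a Yang--Mills connection, in fact an absolute minimizer of the energy, for some Riemannian metric. The existence of a Yang--Mills connection for some metric was known in every other dimension. The proof rests on two gluing theorems for instantons, one for connected sums and one for surgery along circles, in which the metric is a parameter and no obstruction space is assumed to vanish. They adapt a scheme that He and Parker developed for $\Z_2$-harmonic spinors.

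The same theorems show that if $G$ is simple and simply connected, then a $G$-bundle admits a non-flat anti-self-dual connection for some metric if and only if its charge is positive, and that this connection may be taken to have holonomy $G$. This removes the lower bound on the charge from Taubes's existence theorem, at the cost of choosing the metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Yang--Mills connections are the critical points of the energy $\YM(A)=\int|F_A|^2$, and the first question about them is whether a given principal bundle has one. Over closed manifolds of dimension at most three, Uhlenbeck's compactness theorem \cite{UhlLp} produces a minimizer for every metric. In higher dimensions the direct method fails, and one asks instead whether the metric can be chosen so that a solution exists. For harmonic maps this is called the rendering problem, and Eells and Ferreira \cite{EF} solved it by a conformal change on domains of dimension at least three. Katagiri \cite{Kat} did the same for Yang--Mills connections in all dimensions at least five.

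Neither argument applies in dimension four, where the energy is conformally invariant and minimizing sequences form bubbles. Sedlacek \cite{Sed} proved that a minimizing sequence has a Yang--Mills limit, but the limit may live on a different bundle. The main source of solutions on a prescribed bundle is the anti-self-duality equation. Taubes constructed anti-self-dual $\SU(2)$-connections of every positive charge when $b^+=0$ \cite{Tau82}, and in general when the charge exceeds a bound that grows with $b^+$ \cite{Tau84}. For a fixed metric some such bound is necessary. There is no instanton of charge one on a flat torus \cite{BvB}, and a generic metric has no irreducible $\SU(2)$-instanton when the expected dimension is negative \cite{FU}. The structure group imposes bounds of its own: on the round $S^4$, an irreducible $\SU(N)$-instanton has charge at least $N/2$ \cite{AHS}.

To our knowledge, it has remained open whether these bundles of small charge carry instantons for special metrics, and whether every bundle over a 4-manifold carries a Yang--Mills connection for some metric. In this article we answer the first question for all simply connected simple groups (Corollary \ref{simplyconnected}), and the second for all compact connected groups and all closed oriented 4-manifolds (Theorem \ref{rendering}).

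\subsection{Instantons on 4-manifolds}
Let $(X,g)$ be a closed oriented Riemannian 4-manifold. Except in Theorem \ref{rendering}, the structure group is a product $G=G_1\times\dots\times G_s$ of compact connected groups with simple Lie algebras $\g_i$. Fix signs $\sigma_i=\pm1$, and let $\sigma$ act on $\g_i$ by $\sigma_i$. For a $G$-bundle $P\to X$, the involution $\sigma\star$ splits $\Lambda^2\otimes\ad P$ into eigenbundles $E^+\oplus E^-$, and we write $F_A=F_A^++F_A^-$. A connection is an {\bf instanton} if
\begin{equation}\label{asd}
F_A^+=0.
\end{equation}
For $s=1$ and $\sigma=1$ this is the anti-self-duality equation. Several factors and both signs are needed only for Theorem \ref{rendering}.

The {\bf basic instanton} in $G_i$ is the charge one $\SU(2)$-instanton on the round $S^4$, mapped into $G_i$ by the homomorphism of a long root \cite{AHS}, with the orientation reversed if $\sigma_i=-1$. We scale the inner product on $\g_i$ so that its energy is $8\pi^2$. If $F_i$ is the $\g_i$-component of the curvature, the {\bf charges}
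\[
\kappa_i(P)=\frac{1}{8\pi^2}\left(\|F_i^-\|_{L^2}^2-\|F_i^+\|_{L^2}^2\right)
\]
are independent of the connection and the metric. Thus $\YM(A)=8\pi^2\sum\kappa_i+2\|F_A^+\|^2_{L^2}$, and instantons are absolute minimizers.

Let $w(P)\in H^2(X;\pi_1G)$ be the obstruction to lifting $P$ to the universal cover of $G$, and suppose $X$ is connected. Since $\pi_2G=0$, the class $w(P)$ determines $P$ on the complement of a ball. Changing the extension over the ball by $k\in\pi_3G=\Z^s$ adds $k$ to the charges. Hence $w$ and $\kappa$ determine $P$, and we write $P[k]$ for the bundle with invariants $w(P)$ and $\kappa(P)+k$.

\subsection{Main Results}
The gluing theorems produce, and then preserve, the following two properties.

\begin{defn}\label{fulldef}
An instanton on a connected 4-manifold is said to be
\begin{enumerate}
\item[(i)] (Full) if its holonomy Lie algebra is $\g$, so that its holonomy group is $G$.
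\item[(ii)] (Regular) if the linearization of \eqref{asd} with respect to the connection and the conformal class together is surjective.
\end{enumerate}
\end{defn}

The first theorem places no condition on the deformation theory of the summands. They may be reducible or obstructed, and all but one of them may be flat.

\begin{thm}\label{maina}
Let $A$ be an instanton on a bundle $P$ over a closed oriented Riemannian 4-manifold $X_0$ with components $X_1,\dots,X_m$. Assume that none of the curvatures $F_1,\dots,F_s$ vanishes identically on $X_0$. Then for some $n\geq0$ the manifold
\[
X_1\#\cdots\#X_m\#\,n(S^1\times S^3)
\]
has a metric admitting a full, regular instanton. Its bundle agrees with $P$ away from the necks and has the same total charges.
\end{thm}

The second theorem can be used to remove the additional summands.

\begin{thm}\label{mainb}
Let $A$ be a full, regular instanton on $P\to X$, and let $X'$ be obtained from $X$ by surgery on finitely many disjoint framed circles. Then $X'$ has a metric admitting a full, regular instanton. Its bundle agrees with $P$ away from the circles and has the same charges.
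\end{thm}

The strategy is taken from the work of He and Parker \cite{HP} on $\Z_2$-harmonic spinors. They obtain solutions on an arbitrary 3-manifold by summing with a standard model, either at a point or along a knot, and they remove the cokernel by a finite-dimensional family of perturbations in a parameterized implicit function theorem. Along a knot, the pinching neck has an unbounded number of obstructions, which they cancel using parameters that vary along the knot \cite[Sec.~3.4]{HP}.

For instantons the only available parameter is the metric, and varying it has no effect on a flat summand. We therefore join the summands by many necks, each of which carries curvature across in a different direction of the Lie algebra. The necks can be balanced against one another, and metric variations on them span the cokernel. In the surgery step, gauge transformations varying along the circle cancel all but finitely many obstructions. The remaining ones measure the holonomy, and are cancelled by moving the circle. Since no derivatives are lost, Nash--Moser theory is not needed.

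Several other ingredients have earlier sources. The leading interaction across a neck, and the idea of balancing many such terms, are due to Taubes \cite{Tau84} and Donaldson \cite{Don86}, and we use the linear theory of \cite[Sec.~7.2]{DK}. Transversality by metric variations originates in \cite{FU}. Transporting a geometric property through surgeries follows Gromov--Lawson \cite{GL} and, for Dirac operators, \cite{Dahl,ADH}.

\subsection{Examples and Applications: Instantons}
Writing $X=X\#S^4\#\cdots\#S^4$ and applying the two theorems in turn gives the following.

\begin{thm}\label{existence}
Let $X$ be a closed connected oriented 4-manifold, and suppose that $P\to X$ admits an instanton for some metric. Let $k\in\Z^s$ satisfy $k_i\geq0$ and $\kappa_i(P)+k_i>0$ for all $i$. Then $P[k]$ admits a full, regular instanton for some metric.
\end{thm}

\begin{cor}\label{simplyconnected}
Let $G$ be compact, simple and simply connected. A $G$-bundle over a closed connected oriented 4-manifold admits a non-flat anti-self-dual connection for some metric if and only if its charge is positive. In this case the connection may be chosen to have holonomy group $G$.
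\end{cor}

\begin{proof}
A non-flat instanton has positive charge. Conversely, $w(P)=0$, so a bundle of charge $k\geq 1$ is $P_0[k]$ with $P_0$ trivial. Apply Theorem \ref{existence} to the product connection on $P_0$.
\end{proof}

For example, $T^4$ and the K3 manifold have metrics with irreducible $\SU(2)$-instantons of charge one. The sphere $S^4$ has metrics with charge one instantons of holonomy $\SU(N)$ for any given $N$, and of holonomy $E_8$.

\subsection{Examples and Applications: Yang--Mills Connections}
When $G$ is not simply connected, there may be no instanton with which to start. In that case we show that a minimizing sequence cannot change the bundle. Combining the two alternatives solves the rendering problem in dimension four.

\begin{thm}\label{rendering}
Let $G$ be any compact connected Lie group, and let $P$ be a principal $G$-bundle over a closed oriented 4-manifold $X$. Then $X$ has a smooth metric for which the infimum of $\YM$ on $P$ is attained by a smooth connection. In particular, $P$ admits a Yang--Mills connection for this metric.
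\end{thm}

\begin{rem}
The minimizer need not exist for a generic metric. On the $\SU(2)$-bundle of charge one over K3, the infimum is $8\pi^2$ by Lemma \ref{energy}(a), so a minimizer is an instanton. The expected dimension is $-4$, and generic metrics have no such instanton \cite{FU,DK}. We also do not claim that Corollary \ref{simplyconnected} holds when $\pi_1G\neq0$. There Theorem \ref{rendering} gives a minimizer, but for small charges we do not know whether it can be made anti-self-dual.
\end{rem}

Section \ref{section2} sets up the implicit function theorem, Section \ref{section3} proves Theorems \ref{maina} and \ref{mainb}, and Section \ref{section4} proves Theorems \ref{existence} and \ref{rendering}.

\section{Deformation Theory}\label{section2}

This section gives a criterion for correcting an approximate instanton by changing both the connection and the metric. We work with the $L^4$-norm on 1-forms, the $L^2$-norm on 2-forms and the $L^{4/3}$-norm on 3-forms, all of which are conformally invariant.

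\subsection{Deformations of the Conformal Class}
A bundle map $\mu:\Lambda^-\to\Lambda^+$ of pointwise operator norm less than $1$ determines a conformal class $[g_\mu]$. Its anti-self-dual forms are the graph of $\mu$, and its self-dual forms are the graph of the transpose $\mu^T$ \cite[Sec.~1.1]{DK}. Let $\mu$ act from $E^-$ to $E^+$ by $\mu$ on the summands with $\sigma_i=1$ and by $\mu^T$ on the others. Then $A+a$ is a $g_\mu$-instanton if and only if
\begin{equation}\label{fulleq}
\mathcal F(a,\mu):=F^+_{A+a}-\mu F^-_{A+a}=F_A^++L_A(a,\mu)+\mathcal N(a,\mu)
\end{equation}
vanishes, where
\[
L_A(a,\mu)=d_A^+a-\mu F_A^-,\qquad
\mathcal N(a,\mu)=\tfrac12[a\wedge a]^+-\mu\left(d_A^-a+\tfrac12[a\wedge a]^-\right).
\]
If $A$ is an instanton, the cokernel of $d_A^+$ is the finite-dimensional space
\[
H_A=\{\ph\in\Gamma(E^+)\ |\ d_A\ph=0\}.
\]
Regularity means that $L_A$ is surjective, and in that case a finite-dimensional space of smooth $\mu$ suffices.

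For $F\in E^-$ and $\ph\in E^+$ define $T(F,\ph)\in\operatorname{Hom}(\Lambda^-,\Lambda^+)$ by $\br T(F,\ph),\mu\kt=\br\mu F,\ph\kt$. On each simple summand, $T$ is the contraction of the Lie algebra factors. Thus $T(F_i,\ph_i)=0$ exactly when the components of $F_i$ and those of $\ph_i$ span orthogonal subspaces of $\g_i$.

\subsection{Weak Limits and Holonomy}
We use the following compactness theorem, which relies on \cite{UhlLp,UhlRem}.

\begin{thm}[Sedlacek \cite{Sed}]\label{sedlacek}
Let $A_j$ be a minimizing sequence for $\YM$ on $P\to(X,g)$. There is a smooth Yang--Mills connection $A'$ on a bundle $P'\to X$ with $w(P')=w(P)$, and a cover of the complement of a finite set by balls, with the following property. Along a subsequence, and in suitable trivializations over these balls, the connections, curvatures and transition functions converge to those of $A'$ and $P'$, weakly in $W^{1,2}$, $L^2$ and $W^{1,4}$ respectively. \qed
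\end{thm}

Let $\mathcal W$ be the Banach space of $\ad P$-valued 1-forms $a\in L^4$ with $d_Aa\in L^2$.

\begin{lm}\label{smooth}
Let $X$ be connected, $A$ smooth and $a\in\mathcal W$. If $A+a$ solves \eqref{asd} for a smooth metric, then a $W^{1,4}$ bundle isomorphism carries it to a smooth instanton on a bundle isomorphic to $P$.
\end{lm}

\begin{proof}
Choose smooth $a_j\to a$ in $\mathcal W$. The curvatures of $A_j=A+a_j$ converge in $L^2$ and $F^+_{A_j}\to0$, so Theorem \ref{sedlacek} applies. On each ball, let $u_j$ compare a fixed trivialization of $P$ with the one in that theorem, in which $A_j$ has connection form $A_j'$. The equation $du_j=u_jA_j-A_j'u_j$ bounds $u_j$ in $W^{1,4}$.

The limits along a subsequence patch to an isomorphism $u:P\to P'$ which carries $A+a$ to $A'$ and $F_{A+a}$ to $F_{A'}$. Since $u$ is bounded and $du=u(A+a)-A'u\in L^4$, it is $W^{1,4}$ across the finite set. Thus $A'$ is an instanton and $\kappa(P')=\kappa(P)$, so $P'\simeq P$.
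\end{proof}

Let $\pi_i$ be the projection of $\ad P$ onto its $i$-th summand. Let $\operatorname{End}_0\subset\operatorname{End}(\ad P)$ be the subbundle orthogonal to $\pi_1,\dots,\pi_s$. By Schur's lemma, no non-zero element of a fiber of $\operatorname{End}_0$ commutes with $G$.

\begin{lm}\label{holonomy}
Let $X$ be connected, and let $A$ be a smooth connection for which no $F_i$ vanishes identically. Its holonomy algebra is $\g$ if and only if $\operatorname{End}_0$ has no non-zero parallel section.
\end{lm}

\begin{proof}
One direction is Schur's lemma. For the other, the holonomy algebra defines a parallel subbundle of $\ad P$. The orthogonal projection onto it is parallel, so it is a combination of the $\pi_i$. The holonomy algebra is therefore an ideal. It contains the values of the curvature, so it is $\g$.
\end{proof}

\subsection{An Implicit Function Theorem for Instantons}

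\begin{thm}\label{IFT}
Let $A$ be a smooth connection on $P$ over a closed connected $(X,g)$, and let $V$ be a finite-dimensional space of smooth maps $\mu$. Let $\|\cdot\|_*$ be a norm on $L^2(E^+)$ equivalent to the usual one, and let $K>0$. Assume that
\begin{itemize}
\item[(I)] $L_A:\mathcal W\oplus V\to L^2(E^+)$ has a bounded right inverse $\mathcal P$,
\item[(II)] for $\|\psi\|_*\leq 1/(2K)$, the $V$-component of $\mathcal P\psi$ has supremum norm less than $1$, and the derivative of $\mathcal N\circ\mathcal P$ at $\psi$ has norm at most $K\|\psi\|_*$,
\item[(III)] $\|F_A^+\|_*\leq1/(4K)$.
\end{itemize}
Then there is $(a,\mu)=\mathcal P\psi$ with $\|\psi\|_*\leq2\|F_A^+\|_*$ such that $A+a$ is $W^{1,4}$-equivalent to a smooth, regular $g_\mu$-instanton on $P$.
\end{thm}

\begin{proof}
The map $\psi\mapsto-F_A^+-\mathcal N(\mathcal P\psi)$ preserves the ball of radius $2\|F_A^+\|_*$ and has Lipschitz constant at most $\frac12$ there. Its fixed point gives a zero of \eqref{fulleq}, to which Lemma \ref{smooth} applies.

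At the fixed point the derivative of $\mathcal F\circ\mathcal P$ is within $\frac12$ of the identity, so $d\mathcal F$ is surjective. The map $\omega\mapsto\omega^+-\mu\omega^-$ is the projection onto the bundle $E^+$ of $g_\mu$, followed by a bundle isomorphism. Hence, at a zero, $d\mathcal F$ is the operator $L_{A+a}$ of the metric $g_\mu$, up to this isomorphism and a change of chart on the space of conformal classes. Finally, $W^{1,4}$ bundle isomorphisms preserve $\mathcal W$ and $L^2$, so the smooth instanton is regular.
\end{proof}

\section{Gluing Analysis}\label{section3}

We now verify (I)--(III) in two settings. In each, we construct an approximate solution, estimate its error, and patch together a right inverse. Subsection \ref{necks} treats connected sums, where the cokernel is controlled at second order in the neck parameter. Subsection \ref{surgery} treats surgery, where the right inverse is not uniformly bounded but the error is small enough to compensate. Constants $C$ are independent of the small parameters $\lambda$ and $\e$.

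\subsection{Neck Stretching: Connected Sums}\label{necks}
Let $A$ be a smooth connection on $P\to X_0$. We do not yet assume that it is an instanton. A {\bf neck datum} $\theta=(p,q,R,\tau)$ consists of distinct points $p,q\in X_0$, an orientation-reversing isometry $R:T_pX_0\to T_qX_0$, and a $G$-equivariant identification $\tau$ of $P_p$ with $P_q$. Using $\tau$ to identify the fibers of $\ad P$, set
\begin{equation}\label{Qdef}
Q_\theta(\ph)=\br R^*F_A(q),\ph(p)\kt+\br R_*F_A(p),\ph(q)\kt,\qquad\ph\in\Gamma(E^+).
\end{equation}
Since $\g$ has no invariant vectors, the average of $Q_\theta$ over $\tau$ is zero.

\subsubsection{Approximate Solutions}
Fix finitely many data $\theta_\alpha$ whose points are all distinct, and weights $t_\alpha>0$. For small $\lambda>0$ put $\ell_\alpha=\sqrt{t_\alpha}\,\lambda$ and $\rho=\lambda^{1/8}$. We describe one neck and omit $\alpha$.

Let $x,y$ be normal coordinates at $p,q$. Remove the balls $|x|\leq\ell/\rho$ and $|y|\leq\ell/\rho$, and identify the annuli $\ell/\rho<|x|<\rho$ and $\ell/\rho<|y|<\rho$ by
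\[
y=\ell\,Rx/|x|^2,\qquad\text{so that}\qquad|x||y|=\ell.
\]
Glue the bundles by $\tau$ in the radial gauges at $p$ and $q$. Doing this for all $\alpha$ gives a bundle over an oriented manifold $X_\lambda$.

On the neck we measure tensors with the cylindrical metric $g_{\rm cyl}=|x|^{-2}dx^2=|y|^{-2}dy^2$. Near $p$ write $|x|^{-2}g=g_{\rm cyl}+h_p$. Let $A_p$, $F_p$ and $\ph_p$ be the expressions in radial gauge of $A$, its curvature, and a smooth section $\ph$ of $E^+$. These four tensors and their derivatives are $O(|x|^2)$. The corresponding tensors at $q$ are $O(|y|^2)$.

Choose a cut-off function $\beta$ equal to $1$ on $[0,\frac12]$ and $0$ on $[\frac34,\infty)$, and put $\beta_p=\beta(|y|/\rho)$ and $\beta_q=\beta(|x|/\rho)$. On the neck define
\[
[g_\lambda]=[g_{\rm cyl}+\beta_ph_p+\beta_qh_q],\qquad A_\lambda=\beta_pA_p+\beta_qA_q,\qquad\wt\ph=(\beta_p\ph_p+\beta_q\ph_q)^+.
\]
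They extend by $[g]$, $A$ and $\ph$ to the rest of $X_\lambda$. The glued bundle has the same total charges as $P$, because $w$ is unchanged away from the necks and the necks carry energy $o(1)$.

\begin{lm}\label{neckerror}
Write $F^+_{A_\lambda}=\wt{F_A^+}+e_\lambda$. Then $\|e_\lambda\|_{L^2}=O(\lambda^{7/4})$. If $\ph\in\Gamma(E^+)$ satisfies $d_A\ph=0$, then
\[
\|d_{A_\lambda}\wt\ph\|_{L^{4/3}}=O(\lambda^{7/4}),\qquad
\br e_\lambda,\wt\ph\kt_{L^2}=-\frac{\pi^2}{2}\lambda^2\sum_\alpha t_\alpha Q_{\theta_\alpha}(\ph)+o(\lambda^2).
\]
\end{lm}

\begin{proof}
All errors are supported on the necks. A product of a tensor from $p$ with a tensor from $q$ is $O(|x|^2|y|^2)=O(\lambda^2)$. The same bound holds for a product of two tensors from $p$ on the set $\beta_p\neq1$, where $|x|\leq|y|$, and symmetrically for $q$. This covers the quadratic terms created by the cut-offs and the change of conformal class. Hence, pointwise,
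\[
e_\lambda=(d\beta_p\wedge A_p+d\beta_q\wedge A_q)^++O(\lambda^2),\qquad
d_{A_\lambda}\wt\ph=d\beta_p\wedge\ph_p+d\beta_q\wedge\ph_q+O(\lambda^2).
\]
The displayed terms have size $O(\lambda^2\rho^{-2})=O(\lambda^{7/4})$ and are supported on cylinders of bounded length. The whole neck has length $O(\log(1/\lambda))$. This proves both norm estimates.

Since $|\wt\ph|\leq C(|x|^2+|y|^2)$, the remainder contributes $O(\lambda^2\rho^2)$ to the pairing. On the support of $d\beta_q$ we may replace $\wt\ph$ by the constant form $\ph(p)$, and $A_q$ by its leading term
\[
\tfrac12\iota_yF_A(q)=\frac{\ell^2}{2|x|^4}\,\iota_xR^*F_A(q),
\]
at a cost of $O(\lambda^2\rho)$. By Stokes' theorem on the Euclidean ball, the integral of this 1-form wedged with $\sigma\ph(p)$ over any sphere $|x|=\text{const}$ is $\frac{\pi^2}{2}\ell^2\br R^*F_A(q),\ph(p)\kt$. As $\beta_q$ decreases from $1$ to $0$, we obtain $-\frac{\pi^2}{2}\ell^2$ times the first term of \eqref{Qdef}. The term $d\beta_p\wedge A_p$ gives the second.
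\end{proof}

\subsubsection{Balancing the Necks}
From now until the end of Subsection \ref{necks}, $A$ is as in Theorem \ref{maina}. In the coordinate $z=x/\sqrt\ell$, call $\frac12<|z|<2$ the {\bf middle annulus}, and let $\jmath(z)=Rz/|z|^2$. On this annulus,
\begin{equation}\label{middle}
\ell^{-1}F_{A_\lambda}\longrightarrow F_A(p)+\jmath^*F_A(q),\qquad\ell^{-1}\wt\ph\longrightarrow\ph(p)+\jmath^*\ph(q)
\end{equation}
uniformly as $\lambda\to0$. The map $\jmath$ is conformal and preserves orientation, so the limits lie in $E^-$ and $E^+$. Let $T_\theta(\ph)$ be the tensor on the annulus obtained by applying $T$ to them.

\begin{lm}\label{balance}
The data $\theta_\alpha$ and the weights $t_\alpha>0$ can be chosen so that $X_\lambda$ is connected and
\begin{enumerate}
\item[(a)] if $\ph\in H_A$ and $T_{\theta_\alpha}(\ph)=0$ for all $\alpha$, then $\ph=0$,
\item[(b)] if $S$ is a parallel section of $\operatorname{End}_0$ over $X_0$ and $\tau_\alpha$ carries $S(p_\alpha)$ to $S(q_\alpha)$ for all $\alpha$, then $S=0$,
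\item[(c)] $\sum_\alpha t_\alpha Q_{\theta_\alpha}=0$ on $H_A$.
\end{enumerate}
\end{lm}

\begin{proof}
Suppose that $T_\theta(\ph)=0$ for every datum $\theta$. The tensor $T_\theta(\ph)$ is the sum of a term independent of $\tau$ and the mixed terms
\begin{equation}\label{mixed}
T(\jmath^*F_i(q),\ph_i(p))+T(F_i(p),\jmath^*\ph_i(q)),\qquad i=1,\dots,s.
\end{equation}
The $i$-th mixed term depends only on the $G_i$-component of $\tau$ and has average zero, so each vanishes separately. Now compose $R$ with the subgroup $\SU(2)\subset \mathrm{SO}(T_qX_0)$ that fixes the 2-forms of the same duality as $F_i(q)$. Averaging over this subgroup leaves the first term of \eqref{mixed} unchanged and kills the second. So the first vanishes for all $\tau$. Since $\g_i$ is irreducible, either $F_i(q)=0$ or $\ph_i(p)=0$. Choosing $q$ with $F_i(q)\neq0$ gives $\ph_i=0$.

Similarly, if $S$ is matched by every datum, then each $S(p)$ commutes with $G$, so $S=0$. The spaces in (a) and (b) are finite-dimensional, so finitely many data suffice for both.

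Let $W\subset H_A^*$ be the span of all the $Q_\theta$. A linear function on $W$ that is non-negative on every $Q_\theta$ has average zero over $\tau$, and is therefore zero. Hence the convex cone generated by the $Q_\theta$ is $W$, and finitely many of them already generate $W$ as a cone.

Take the union of these finite sets of data, together with data joining the components of $X_0$. All the properties obtained are open, so we may perturb the points to be distinct. Finally, $-\sum Q_{\theta_\alpha}$ is a non-negative combination of the $Q_{\theta_\alpha}$, which gives (c) with positive weights.
\end{proof}

\subsubsection{Parametrix Patching}
Fix such a choice. For $\psi\in L^2(X_\lambda;E^+)$ let $\Pi\psi\in H_A^*$ be the functional $\ph\mapsto\br\psi,\wt\ph\kt_{L^2}$, and set
\[
\|\psi\|_*=\lambda^{-1}\|\psi\|_{L^2}+\lambda^{-2}|\Pi\psi|.
\]

\begin{prop}\label{neckinverse}
For small $\lambda$, the operator $L_{A_\lambda}$ has a right inverse $\mathcal P\psi=(a,\mu)$, where $\mu$ lies in a finite-dimensional space of smooth maps supported on the closures of the middle annuli, and
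\[
\lambda^{-1}\left(\|a\|_{L^4}+\|d_{A_\lambda}a\|_{L^2}\right)+\|\mu\|_{L^\infty}\leq C\|\psi\|_*.
\]
\end{prop}

\begin{proof}
\underline{Step 1:} We first solve
\begin{equation}\label{modH}
d^+_{A_\lambda}a+\wt\ph=\psi,\qquad\ph\in H_A,\qquad\|a\|_{L^4}+\|d_{A_\lambda}a\|_{L^2}+|\ph|\leq C\|\psi\|_{L^2},
\end{equation}
linearly in $\psi$. Cutting $X_\lambda$ along the spheres $|x|=\sqrt\ell$ identifies it with the complement of balls in $X_0$. Extend $\psi$ by zero over these balls and project it to the bundle $E^+$ of $g$. By Hodge theory on $X_0$, the result is $d_A^+a_0+\ph$ with $\|a_0\|_{W^{1,2}}+|\ph|\leq C\|\psi\|_{L^2}$.

Let $\zeta$ be a logarithmic cut-off function on $X_0$, equal to $1$ outside the balls of radius $\sqrt\ell$ and to $0$ on the balls of radius $\ell^{3/4}$. Then $\|d\zeta\|_{L^4}\to0$. Push $\zeta a_0$ forward to a form $a$ on $X_\lambda$, adding the two contributions where they overlap. On the support of $\zeta$, the difference of the conformal classes tends to zero uniformly, and $A_\lambda-A$ tends to zero in $L^4$. Thus $(a,\ph)$ satisfies the bound in \eqref{modH} and solves the equation up to an error $o(1)\|\psi\|_{L^2}$. A Neumann series removes the error.

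\smallskip
\underline{Step 2:} Let $\vartheta(z)\geq 0$ be a smooth function that is positive exactly on the middle annulus. For $\ph\in H_A$ let $\mu_\ph$ equal $\vartheta\,T_{\theta_\alpha}(\ph)$ on the $\alpha$-th neck, projected to the bundles $\Lambda^\pm$ of $g_\lambda$. By \eqref{middle},
\[
\lambda^{-2}\br\mu_\ph F^-_{A_\lambda},\wt{\ph'}\kt_{L^2}\longrightarrow\sum_\alpha t_\alpha\int\vartheta\,\br T_{\theta_\alpha}(\ph),T_{\theta_\alpha}(\ph')\kt\,dz.
\]
The limit is positive definite by Lemma \ref{balance}(a). So, given $\psi$, there is a unique $\mu$ of this form with $\Pi(\mu F^-_{A_\lambda})=-\Pi\psi$. It satisfies $\|\mu\|_{L^\infty}\leq C\|\psi\|_*$, and \eqref{middle} gives $\|\mu F^-_{A_\lambda}\|_{L^2}\leq C\lambda\|\psi\|_*$.

\smallskip
\underline{Step 3:} Apply Step 1 to $\psi'=\psi+\mu F^-_{A_\lambda}$, which has $\Pi\psi'=0$ and $\|\psi'\|_{L^2}\leq C\lambda\|\psi\|_*$. The resulting $(a,\mu)$ obeys the required bound, and $L_{A_\lambda}(a,\mu)=\psi-\wt\ph$. Pairing \eqref{modH} with $\wt\ph$, integrating by parts and using Lemma \ref{neckerror},
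\[
|\ph|^2\leq C\|\wt\ph\|^2_{L^2}\leq C\lambda^{7/4}\|a\|_{L^4}|\ph|.
\]
Therefore $\|\wt\ph\|_*\leq C\lambda^{-2}|\ph|\leq C\lambda^{3/4}\|\psi\|_*$, and a second Neumann series gives $\mathcal P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maina}]
Proposition \ref{neckinverse} gives (I). For (II), let $(a,\mu)$ and $(a',\mu')$ be the images of elements of unit $*$-norm. The terms $[a\wedge a']$ and $\mu[a\wedge a']$ are $O(\lambda^2)$ in $L^2$, so they have bounded $*$-norm. The term $\mu\,d^-_{A_\lambda}a'$ is $O(\lambda)$ in $L^2$. It is supported on the middle annuli, where $\|\wt\ph\|_{L^2}\leq C\lambda|\ph|$, so it too has bounded $*$-norm. Hence (II) holds with $K$ large and independent of $\lambda$. Lemmas \ref{neckerror} and \ref{balance}(c) give $\|F^+_{A_\lambda}\|_*\to0$, which is (III).

Theorem \ref{IFT} now produces a regular instanton equivalent to $A_\lambda+a_\lambda$, with $\|a_\lambda\|_{L^4}\leq C\lambda$. All its charges are positive. If it fails to be full along a sequence $\lambda\to0$, then Lemma \ref{holonomy} gives $W^{1,4}$ sections $S_\lambda$ of $\operatorname{End}_0$ with
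\[
|S_\lambda|=1,\qquad\nabla_{A_\lambda}S_\lambda=-[a_\lambda,S_\lambda].
\]
A subsequence converges, away from the points $p_\alpha,q_\alpha$, to an $A$-parallel section $S$ of unit length. Fix a small $\delta>0$. Integrating along a neck, and using H\"older's inequality, the averages of $S_\lambda$ over $|x|=\delta$ and $|y|=\delta$ differ by at most
\[
C\delta^2+C\|a_\lambda\|_{L^4}\log(1/\lambda)^{3/4}.
\]
Letting $\lambda\to0$ and then $\delta\to0$ shows that $\tau_\alpha$ carries $S(p_\alpha)$ to $S(q_\alpha)$. This contradicts Lemma \ref{balance}(b).

Finally, the necks in a spanning tree form the connected sum of the components, and each other neck adds a summand $S^1\times S^3$.
\end{proof}

\subsection{Neck Pinching: Surgery on Circles}\label{surgery}
Let $A$ be a full, regular instanton on $X$. Pulling back $(g,A)$ by a diffeomorphism isotopic to the identity does not change the bundle, so we are free to isotope the surgery circles.

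\subsubsection{Deformations of the Circles}

\begin{lm}\label{circles}
Any finite collection of disjoint embedded circles in $X$ is isotopic to a collection $\gamma_1,\dots,\gamma_n$ along which $A$ has trivial holonomy, with the following property. For every $h\in\g^n$ there is a smooth $(a_h,\mu_h)\in\ker L_A$ such that $\oint_{\gamma_j}a_h=h_j$ in a parallel frame along each $\gamma_j$.
\end{lm}

\begin{proof}
Under a variation $v$ of a path $c$ with fixed endpoints, the derivative of parallel transport is $\pm\int F_A(v,\dot c)$, computed in a parallel frame. By the Ambrose--Singer theorem \cite{AS}, $\g$ is spanned by finitely many values $F_A(v,v')$, transported to a base point along certain paths. Consider a path that travels out and back along each of these, passing through its far end with velocity $v'$. For this path the derivative of parallel transport is surjective.

Surjectivity is a $C^1$-open condition. After perturbing, we obtain disjoint embedded arcs $c_1,\dots,c_n$ for which it holds, using only variations supported in a compact subarc of the interior. The Ambrose--Singer paths may be chosen to miss these arcs. So the subarcs have disjoint closed ball neighborhoods $B_j$, each missing the other arcs, such that $A$ is still full on $X\setminus\bigcup B_j$. For each $j$ there is a finite-dimensional family $f_\nu$ of diffeomorphisms supported in $B_j$, with $f_0=\mathrm{id}$, such that parallel transport along $f_\nu(c_j)$ is a submersion in $\nu$ near $0$.

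Close up $c_j$ to a loop in the required free homotopy class by a path in $X\setminus\bigcup B_j$. By inserting a null-homotopic loop in this complement, we can make the holonomy trivial. Next perturb the closing paths so that the loops are smooth, embedded and disjoint. This changes the holonomies by an arbitrarily small amount, which we correct by replacing $c_j$ with a suitable $f_\nu(c_j)$. The resulting loops $\gamma_j$ are still embedded and disjoint. They are isotopic to the given ones, since homotopy implies isotopy for links in a 4-manifold.

For a vector field $v$ supported in $B_j$, diffeomorphism invariance gives $(\iota_vF_A,\mu_v)\in\ker L_A$, where $\mu_v$ is the Lie derivative of the conformal class. The periods of $\iota_vF_A$ vanish on the other circles. On $\gamma_j$ they span $\g$, by the submersion property.
\end{proof}

\subsubsection{Approximate Solutions}
The constructions below take place in disjoint neighborhoods of the $\gamma_j$, so we write them for a single circle $\gamma$. Its framing gives a tube $N=S^1\times B^3$ with coordinates $t\in\R/\Z$ and $x$, and we put $r=|x|\leq1$. Trivialize $P$ over $N$ by a parallel frame along $\gamma$ and radial parallel transport, so that
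\begin{equation}\label{Asmall}
|A|\leq Cr.
\end{equation}
We choose $(a_h,\mu_h)$ to be linear in $h$. By adding to $a_h$ a term in the image of $d_A$, we may assume that $a_h=h\,dt+O(r|h|)$.

Let $\Delta_\e$ be the $\e$-neighborhood of a segment in the plane, with the length chosen so that the perimeter is $1$, and with its boundary slightly rounded to be smooth. Let $Z_\e$ be the product of $\Delta_\e$ with the 2-sphere of radius $\e$. The surgered manifold is
\[
X_\e=\left(X\setminus\{r<\e\}\right)\cup Z_\e,
\]
and the bundle extends trivially over $Z_\e$. Choose a smooth metric $g_\e$ that equals $g$ on $\{r\geq2\e\}$ and is uniformly equivalent to the given metrics on both pieces. The {\bf thin region}
\[
\Omega_\e=Z_\e\cup\{\e\leq r\leq4\e\}
\]
is then uniformly bi-Lipschitz to $[0,1]\times\e Y$, where $\e Y$ denotes $Y=[0,1]\times S^2$ scaled by $\e$.

Let $\chi_\e$ equal $1$ on $Z_\e$ and for $r\leq3\e$, and $0$ for $r\geq4\e$, with $|d\chi_\e|\leq C/\e$. Set $A_\e=(1-\chi_\e)A$ in the trivialization above. This defines a connection on both $X$ and $X_\e$, which is flat on the regions where they differ. The charges are therefore unchanged. By \eqref{Asmall} the curvature of $A_\e$ is uniformly bounded, and $F^+_{A_\e}$ is supported in $\{3\e\leq r\leq4\e\}$. Thus
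\begin{equation}\label{surgeryerror}
\|F^+_{A_\e}\|_{L^2}\leq C\e^{3/2}.
\end{equation}

We need a Poincar\'e lemma on thin domains.

\begin{lm}\label{thin}
Let $Y$ be $B^3$ or $[0,1]\times S^2$, and let $I$ be $[0,1]$ or $S^1$. Each exact $L^2$ 2-form $\omega$ on $I\times\e Y$ has a primitive $a$, depending linearly on $\omega$, with
\[
\e^{-1}\|a\|_{L^2}+\|a\|_{L^4}\leq C\|\omega\|_{L^2}.
\]
\end{lm}

\begin{proof}
The inequality is scale invariant, so consider $\e^{-1}I\times Y$. Cover it by cells $J_k\times Y$, where the intervals $J_k$ and their overlaps have length comparable to $1$ and there are no triple overlaps. Each cell is bi-Lipschitz to a fixed smooth compact manifold with boundary. Hodge theory \cite{Sch} and the Sobolev inequality give primitives $a_k$ with $\|a_k\|_{L^4}\leq C\|\omega\|_{L^2(J_k\times Y)}$.

Since $H^1(Y;\R)=0$, on an overlap $a_k-a_{k+1}=d\xi_k$, where $\xi_k$ has mean zero and $\|\xi_k\|_{L^4}\leq C\|d\xi_k\|_{L^4}$. Patch the primitives by setting $a=a_k-d(\chi_k\xi_k)$ there, with $\chi_k$ rising from $0$ to $1$. Summing the local estimates gives both bounds.
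\end{proof}

\subsubsection{Parametrix Patching}

\begin{prop}\label{surgeryinverse}
For small $\e$, the operator $L_{A_\e}$ on $X_\e$ has a right inverse $\mathcal P\psi=(a'+a'',\mu)$ with the following properties. The map $\mu$ lies in a finite-dimensional space of smooth maps, $a''$ is supported in $N\cap\{r\geq2\e\}$ and is a multiple of $dt$, and
\begin{align*}
\|a'\|_{L^4}+\|d_{A_\e}(a'+a'')\|_{L^2}+\|\mu\|_{L^\infty}&\leq C\e^{-1/2}\|\psi\|_{L^2},\\
\|a''\|_{L^4}&\leq C\e^{-3/4}\|\psi\|_{L^2}.
\end{align*}
\end{prop}

\begin{proof}
All constructions are linear in $\psi$, and we assume $\|\psi\|_{L^2}=1$. We use Hardy's inequality in codimension three, which gives
\begin{equation}\label{hardy}
\|f\|_{L^2(r\leq4\e)}\leq C\e\|f\|_{W^{1,2}(N)}.
\end{equation}
Fix a cut-off function $\chi(r)$, equal to $1$ for $r\leq\frac12$ and supported in $r<1$.

\smallskip
\underline{Step 1: The thin region.} The set $U=Z_\e\cup\{\e\leq r\leq1\}$ is a copy of $D^2\times S^2$, so it embeds in $S^4$. Extend $g_\e$ arbitrarily to $S^4$, and extend $\psi|_U$ by zero. Since $H^2(S^4;\R)=0$, Hodge theory gives an exact $\g$-valued 2-form $\omega$ with $\omega^+=\psi$ on $U$. Exactness implies $\|\omega^-\|_{L^2}=\|\omega^+\|_{L^2}$, so $\|\omega\|_{L^2}\leq\sqrt2$ whatever the metric.

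Let $a_0$ be $\chi_\e$ times the primitive of $\omega$ on $\Omega_\e$ given by Lemma \ref{thin}. Then
\[
\e^{-1}\|a_0\|_{L^2}+\|a_0\|_{L^4}+\|da_0\|_{L^2}\leq C.
\]
The closed form $\omega_1=\omega-da_0$ vanishes on $Z_\e$ and for $r\leq3\e$. It therefore extends by zero to a closed form on the fixed tube $N\subset X$. Since $H^2(N;\R)=0$, we have $\omega_1=da_1$ with $\|a_1\|_{W^{1,2}(N)}\leq C$. In the same way we regard $\psi_1=\psi-d^+a_0$ as a form on $X$. It equals $\omega_1^+$ on $N$.

\smallskip
\underline{Step 2: Solving on $X$.} The remainder
\[
e=\psi_1-d_A^+(\chi a_1)=(1-\chi)\psi_1-(d\chi\wedge a_1)^+-\chi[A\wedge a_1]^+
\]
is bounded in $L^2(X)$ and in $L^4(r\leq\frac12)$. Since $A$ is regular, we can solve $L_A(a_2,\mu_2)=e$ with $d_A^*a_2=0$ and with $\mu_2$ in a fixed finite-dimensional space of smooth maps. Global and interior elliptic estimates give
\[
\|a_2\|_{W^{1,2}(X)}+\|a_2\|_{W^{1,4}(r\leq1/4)}+\|\mu_2\|_{L^\infty}\leq C.
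\]
By H\"older's inequality, $\|da_2\|_{L^2(r\leq4\e)}\leq C\e^{3/4}$. Let $a_3$ be the primitive of $da_2$ on $\{r\leq4\e\}$ given by Lemma \ref{thin}, and set
\[
\hat a=\chi a_1+a_2-\chi_\e a_3.
\]
This form is closed on $\{r<3\e\}$. Using \eqref{hardy}, it satisfies
\begin{equation}\label{ahat}
\|\hat a\|_{L^4}+\|d_A\hat a\|_{L^2}+\e^{-1}\|\hat a\|_{L^2(r\leq4\e)}\leq C,\qquad
\|L_A(\hat a,\mu_2)-\psi_1\|_{L^2}\leq C\e^{3/4}.
\end{equation}

\smallskip
\underline{Step 3: Returning to $X_\e$.} We remove $\hat a$ near $\gamma$ by a gauge transformation and a change of holonomy. Let $b(t)$ be the average of $\hat a(\partial_t)$ over the ball $\{t\}\times\{r<3\e\}$. Put $h=\int_0^1b\,dt$ and $\Xi(t)=\int_0^t(b-h)$. By \eqref{ahat},
\begin{equation}\label{bbounds}
\|b\|_{L^2(S^1)}+|h|+\|\Xi\|_{L^\infty}\leq C\e^{-1/2},\qquad\|b\|_{L^4(S^1)}\leq C\e^{-3/4}.
\end{equation}
On $\{r<3\e\}$ the form $\hat a-b\,dt$ is closed and has zero period, so it equals $d\xi$. The average of $\xi$ over the ball is independent of $t$, and we take it to be zero. The Poincar\'e inequality on each ball then gives $\e^{-1}\|\xi\|_{L^4}+\|d\xi\|_{L^4}\leq C$.

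Let $\chi'_\e$ equal $1$ for $r\leq2\e$ and $0$ for $r\geq3\e$, with $|d\chi_\e'|\leq C/\e$. Define
\[
a^\sharp=\hat a-d_{A_\e}\left(\chi'_\e\xi+\chi\Xi\right)-\left(\chi_\e h\,dt+(1-\chi_\e)a_h\right),\qquad
\mu^\sharp=(1-\chi_\e)(\mu_2-\mu_h).
\]
Both vanish for $r\leq2\e$, so they extend by zero to $X_\e$. Set $\mathcal P_0\psi=(a_0+a^\sharp,\mu^\sharp)$. Take $a''=-\chi b\,dt$ on $\{r\geq2\e\}$ and $a''=0$ elsewhere, and let $a'=a_0+a^\sharp-a''$. The bounds in the proposition follow for $\mathcal P_0$ from \eqref{ahat}, \eqref{bbounds} and the identity
\[
d_{A_\e}d_{A_\e}(\chi'_\e\xi+\chi\Xi)=[F_{A_\e},\chi\Xi],
\]
which holds because $A_\e$ is flat on the support of $\chi'_\e$.

\smallskip
\underline{Step 4: The error.} Apart from the error in \eqref{ahat}, the difference $L_{A_\e}\mathcal P_0\psi-\psi$ consists of the following terms, all supported in $\{r\leq4\e\}$.
\begin{itemize}
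\item The terms $[A_\e\wedge a_0]^+$ and $[(A_\e-A)\wedge\hat a]^+$ are $O(\e^2)$ in $L^2$, by \eqref{Asmall}.
\item The change in the term containing $\mu_2$ is bounded pointwise, so it is $O(\e^{3/2})$ in $L^2$.
\item The gauge term $[F^+_{A_\e},\chi\Xi]$ is $O(\e)$ in $L^2$, by \eqref{surgeryerror} and \eqref{bbounds}.
\item The terms containing $h$ are bounded pointwise by $C|h|$, since $L_A(a_h,\mu_h)=0$ and $a_h-h\,dt=O(r|h|)$. They are $O(\e)$ in $L^2$.
\end{itemize}
Thus $L_{A_\e}\mathcal P_0=1+O(\e^{3/4})$, and we take $\mathcal P=\mathcal P_0(L_{A_\e}\mathcal P_0)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainb}]
We apply Theorem \ref{IFT} on $X_\e$ with the usual $L^2$-norm. Proposition \ref{surgeryinverse} gives (I). The wedge product of two multiples of $dt$ vanishes. So if $(a_1,\mu_1)$ and $(a_2,\mu_2)$ are the images under $\mathcal P$ of unit vectors, then
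\[
\|[a_1\wedge a_2]\|_{L^2}\leq C\e^{-1/2}\e^{-3/4}=C\e^{-5/4},\qquad\|\mu_1d^-_{A_\e}a_2\|_{L^2}\leq C\e^{-1}.
\]
Hence (II) holds with $K=C\e^{-5/4}$, and (III) follows from \eqref{surgeryerror} because $\frac32>\frac54$. We obtain a regular instanton equivalent to $A_\e+a_\e$, with $\|a_\e\|_{L^4}\leq C\e^{3/4}$.

Its charges are those of $A$, which are positive. Suppose that it fails to be full along a sequence $\e\to0$. As in the proof of Theorem \ref{maina}, the unit parallel sections of $\operatorname{End}_0$ given by Lemma \ref{holonomy} have a subsequence converging to a non-zero $A$-parallel section on $X\setminus\bigcup\gamma_j$. But $A$ has holonomy algebra $\g$ on this complement, since the Ambrose--Singer paths may be chosen to miss the circles. This contradicts Lemma \ref{holonomy}.
\end{proof}

\section{Examples and Applications}\label{section4}

\subsection{Instantons of Small Charge}

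\begin{proof}[Proof of Theorem \ref{existence}]
Let $X_0$ be the disjoint union of $X$, with the given instanton, and of $\sum k_i$ round spheres. For each $i$, equip $k_i$ of the spheres with the basic instanton in $G_i$ and the trivial connection in the other factors. Since $\kappa_i(P)+k_i>0$, no $F_i$ vanishes identically on $X_0$. Theorem \ref{maina} gives a full, regular instanton with charges $\kappa(P)+k$.

Choose a ball $B\subset X$ containing all the gluing points that lie in $X$. The glued manifold is obtained from $X$ by replacing $B$ with $B\#\,n(S^1\times S^3)$, and its bundle agrees with $P$ outside this piece. Surgery on the circle $S^1\times\{\mathrm{pt}\}$ turns $S^1\times S^3$ into $S^4$. Applying Theorem \ref{mainb} to these $n$ circles therefore gives a full, regular instanton on $X$ itself. Its bundle agrees with $P$ on $X\setminus B$, so it has the same invariant $w$, and it has charges $\kappa(P)+k$. It is thus $P[k]$.
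\end{proof}

\subsection{Minimizers for a Fixed Metric}
In this subsection $X$ is connected, $s=1$, and the metric $g$ is fixed. Put $m(P)=\inf\|F_A^+\|^2_{L^2}$, the infimum over smooth connections on $P$. The following energy comparison goes back to Taubes \cite{TauPath}. We deduce it from Lemma \ref{neckerror}.

\begin{lm}\label{energy}
\begin{enumerate}
\item[(a)] $m(P[1])\leq m(P)$.
\item[(b)] If $A$ is a Yang--Mills connection on $P$ with $F_A^+\not\equiv0$, then $m(P[1])<\|F_A^+\|_{L^2}^2$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $A$ be any smooth connection on $P$. Join it to the basic instanton by one neck $\theta$ of weight $1$, with $p\in X$ and $q\in S^4$. On $S^4$ use a conformally round metric that is flat near $q$. The inversion $y=\lambda Rx/|x|^2$ then identifies $X_\lambda$ with $X$, and $A_\lambda$ is a connection on $P[1]$.

The class $[g_\lambda]$ equals $[g]$ outside the ball $|x|\leq2\lambda/\rho$, and is within $O(\lambda^{7/4})$ of it inside. On this ball the curvature of $A_\lambda$ is bounded in $L^2$, and $F^+_{A_\lambda}$ is $O(\lambda^{7/4})$ in $L^2$ for either class. With $\ph=F_A^+$, extended by zero to $S^4$, we therefore have
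\[
\|F^+_{A_\lambda}\|^2_{L^2(g)}=\|F_A^+\|_{L^2}^2+2\br e_\lambda,\wt\ph\kt_{L^2}+O(\lambda^{7/2}).
\]
Letting $\lambda\to0$ proves (a).

If $A$ is Yang--Mills, the Bianchi identity gives $d_A\ph=0$. By Lemma \ref{neckerror}, the middle term is then $-\pi^2\lambda^2Q_\theta(\ph)+o(\lambda^2)$. Choose $p$ with $\ph(p)\neq0$. The fiber $E_p^+$ is an irreducible representation of $\mathrm{SO}(4)\times G$, and $R^*F(q)$ is a non-zero element of it. So $Q_\theta(\ph)=\br R^*F(q),\ph(p)\kt$ is not identically zero as a function of $(R,\tau)$. It has average zero, so it is positive for some choice. This proves (b).
\end{proof}

\begin{prop}\label{alternative}
Suppose that $\kappa(P)\geq0$. Then either $\YM$ attains its infimum on $P$, or $P[-k]$ admits a $g$-instanton for some $k\geq1$.
\end{prop}

\begin{proof}
Apply Theorem \ref{sedlacek} to a minimizing sequence on $P$. The limit $A'$ lives on $P[l]$ for some $l\in\Z$. By weak lower semicontinuity, $\|F_{A'}^+\|_{L^2}^2\leq m(P)$. If $l=0$, then $A'$ is a minimizer.

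If $l<0$ and $F^+_{A'}\not\equiv0$, then Lemma \ref{energy} gives
\[
m(P)\leq m(P[l+1])<\|F^+_{A'}\|_{L^2}^2\leq m(P),
\]
which is impossible. So in this case $A'$ is an instanton. If $l>0$, the same argument with $\sigma$ reversed shows that $F^-_{A'}=0$. This forces $\kappa(P)+l\leq0$, contrary to the hypothesis.
\end{proof}

\subsection{The Rendering Problem}

\begin{proof}[Proof of Theorem \ref{rendering}]
We may assume that $X$ is connected. The group $G$ is a finite cover of the product of a torus with adjoint simple groups $G_1,\dots,G_s$. Connections on $P$ correspond to tuples of connections on the induced torus bundle and the induced $G_i$-bundles $P_i$. The energy is a sum of positive multiples of the energies of these. On the torus bundle a connection with harmonic curvature is a minimizer, for any metric. It remains to find one metric for which every $P_i$ has a minimizer.

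Choose the signs $\sigma_i$ so that $\kappa(P_i)\geq0$. For a metric $g$, let $I(g)$ be the set of indices $i$ such that $P_i[-k]$ admits a $g$-instanton for some $k\geq0$. Choose $g$ so that $I=I(g)$ has the largest possible cardinality.

If $i\in I$ and $\kappa(P_i)=0$, then $k=0$ and the instanton is flat, so it is an instanton for every metric. For the remaining $i\in I$ we have $\kappa(P_i)>0$. Apply Theorem \ref{existence} to the product of the corresponding groups, or keep $g$ if there are none. We obtain a single metric $g'$ for which every $P_i$ with $i\in I$ admits an instanton, and hence a minimizer.

In particular $I\subseteq I(g')$, so $I(g')=I$ by maximality. For $i\notin I$ the second alternative of Proposition \ref{alternative} is therefore excluded for the metric $g'$, and $P_i$ has a minimizer as well.
\end{proof}

\end{document}
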